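\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}

\title[The optimal bound for singularities on Fano fibrations]{The optimal bound for singularities on vertical $\epsilon$-log canonical Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

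\begin{document}

\begin{abstract}
Let $(X,B)\to Z$ be a log Calabi-Yau fibration of relative dimension $d$ which has rationally connected general fibres and is $\epsilon$-lc vertically over $Z$. Put $u_1=1/\epsilon$ and $u_{i+1}=u_i(u_i+1)$. We show that if $\epsilon$ is small in terms of $d$, then the induced generalised pair on $Z$ is generalised $\frac{1}{2u_d^2}$-lc. This value is attained whenever $1/\epsilon$ is an integer. In each relative dimension we thus obtain the exact constant in the conjectures of M\textsuperscript{c}Kernan and Shokurov for all but finitely many such $\epsilon$. In particular, the best constant is asymptotic to $\epsilon^{2^d}/2$.
\end{abstract}

\maketitle

\section{Introduction}
Unless another ground field is named, varieties are defined over an algebraically closed field $k$ of characteristic zero.

Let $f:X\to Z$ be a Fano type contraction of relative dimension $d$, and let $(X,B)$ be an $\epsilon$-lc pair with $K_X+B\sim_\R 0/Z$. Shokurov predicted that the generalised pair $(Z,B_Z+M_Z)$ produced by the canonical bundle formula is generalised $\delta$-lc for some $\delta>0$ determined by $d$ and $\epsilon$. This contains M\textsuperscript{c}Kernan's conjecture on the bases of Fano fibrations, and it was proved by Birkar \cite{Bi23}. Birkar and Chen \cite[Theorem 1.3]{BC24} then proved a local form, in which the $\epsilon$-lc condition is imposed only over a closed subvariety of $Z$.

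Neither proof gives the value of $\delta$. For $d=1$ the optimal value was found by Han, Jiang and Luo \cite{HJL22} when $\epsilon=1$, and by Chen \cite{Ch22} for all $\epsilon\le 1$. For toric fibrations, Chen \cite{Ch23} gave an explicit bound of order $\epsilon^{2^d}$ and showed that this order cannot be improved; see also \cite{AB14}. Recently Bie, Du and Yu \cite{BDY26}, building on Jiao \cite{Ji26}, obtained a relative discrepancy bound of order $\epsilon^{2^d}$ outside the toric setting, without optimising the constant.

In this paper we find the exact value of $\delta$ in every relative dimension when $1/\epsilon$ is a large integer. We also weaken the Fano type assumption to rational connectedness of the general fibres.

\begin{defn}
Following \cite{BC24}, a (generalised) pair on $X$ is called \emph{(generalised) $\epsilon$-lc along} a closed subset if every prime divisor over $X$ with centre inside that subset has log discrepancy at least $\epsilon$. It is called \emph{$\epsilon$-lc vertically over $Z$} if the same holds for every prime divisor whose centre does not dominate $Z$.
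\end{defn}

For $d\in\N$ and $\epsilon\in(0,1]$ we put
\begin{equation}\label{eq:delta}
u_1=\frac1\epsilon,\qquad u_{i+1}=u_i(u_i+1),\qquad \delta_d(\epsilon)=\frac1{2u_d^2}.
\end{equation}
For example, $\delta_1(\epsilon)=\epsilon^2/2$ and $\delta_2(\epsilon)=\epsilon^4/(2(1+\epsilon)^2)$.

\begin{thm}\label{thm:main}
For each $d\in\N$ there is $\epsilon_0(d)\in(0,1)$ such that the following holds for all real $\epsilon\in(0,\epsilon_0(d)]$. Suppose that a pair $(X,B)$, a contraction $f:X\to Z$ and a closed subvariety $V\subseteq Z$ satisfy
\begin{itemize}
\item $\dim X-\dim Z=d$,
\item $K_X+B\sim_\R0/Z$,
\item the general fibres of $f$ are rationally connected, and
\item $(X,B)$ is $\epsilon$-lc along $f^{-1}V$.
\end{itemize}
Then $(Z,B_Z+M_Z)$ is generalised $\delta_d(\epsilon)$-lc along $V$.

If $1/\epsilon\in\N$, then $\delta_d(\epsilon)$ cannot be replaced by a larger number, even when $X$ is of Fano type over $Z$ and $V=Z$.
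\end{thm}

\begin{rem}
(1) Varieties of Fano type are rationally connected \cite{Zh06}. So Theorem \ref{thm:main} implies \cite[Theorem 1.3]{BC24} for every $\epsilon>0$, with $\delta=\delta_d(\min\{\epsilon,\epsilon_0(d)\})$. Our proof uses neither that theorem nor the results of \cite{Bi23}.

(2) Some restriction on $\epsilon$ is necessary: the bound $\delta_d(\epsilon)$ is false for $d=2$ and $\epsilon=1$ (Example \ref{exa:nine}). Our $\epsilon_0(d)$ is not explicit, because it depends on the boundedness theorems of \cite{Bi19,Bi21}. We do not determine the optimal constant when $\epsilon>\epsilon_0(d)$. When $1/\epsilon\notin\N$, we determine it only up to the error term in Corollary \ref{cor:vertical}.
\end{rem}

The global version reads as follows.

\begin{cor}\label{cor:vertical}
For $d\in\N$ and $\epsilon\in(0,1]$, let $\delta^{\rm opt}_d(\epsilon)$ be the largest $\delta$ such that $(Z,B_Z+M_Z)$ is generalised $\delta$-lc whenever a pair $(X,B)$ and a contraction $f:X\to Z$ satisfy
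\begin{itemize}
\item $\dim X-\dim Z=d$ and $K_X+B\sim_\R0/Z$,
\item the general fibres of $f$ are rationally connected, and
\item $(X,B)$ is $\epsilon$-lc vertically over $Z$.
\end{itemize}
Then $\delta_d^{\rm opt}(1/q)=\delta_d(1/q)$ for every integer $q\ge1/\epsilon_0(d)$, and
$$\delta_d^{\rm opt}(\epsilon)=\tfrac12\,\epsilon^{2^d}\big(1+O_d(\epsilon)\big)\quad\text{as }\epsilon\to0.$$
\end{cor}

We also get the sharp form of M\textsuperscript{c}Kernan's conjecture and the sharp bound for multiplicities of fibres.

\begin{cor}\label{cor:mult}
Let $d\in\N$ and $\epsilon\in(0,\epsilon_0(d)]$. Suppose that a contraction $f:X\to Z$ satisfies
\begin{itemize}
\item $\dim X-\dim Z=d$,
\item $X$ is klt and $-K_X$ is ample over $Z$, and
\item $X$ is $\epsilon$-lc vertically over $Z$.
\end{itemize}
Then

{\rm(1)} if $K_Z$ is $\Q$-Cartier, $Z$ is $\frac1{2u_d^2}$-lc, and

{\rm(2)} all components of fibres over codimension one points of $Z$ have multiplicity at most $2u_d^2$.

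\noindent Both bounds are attained when $1/\epsilon\in\N$.
\end{cor}

We prove the theorem by breaking $X\to Z$ birationally into a tower of Mori fibre spaces whose general fibres are bounded independently of $\epsilon$. A step of relative dimension $r$ turns $\epsilon$ into $c\epsilon^{r+1}$ (Lemma \ref{lem:bounded}). Here the use of complements and toroidal models follows the strategy of \cite{Bi23}, and the passage through a finite cover by means of the polynomial satisfied by a function is also used in \cite{BDY26}. Toric fibrations with a fixed fibre were studied in \cite{AB14}. Since $r+1<2^r$ for $r\ge2$, only towers of conic bundles matter for small $\epsilon$.

Iterating the optimal bound for one conic bundle loses a constant factor at each step. The main new ingredient is a sharp inequality for two consecutive steps (Lemma \ref{lem:key}). It shows that any loss at one step is repaid at the next. Its proof combines Minkowski's theorem with a formula for thresholds in terms of differences of roots. Related formulas appear in \cite[\S4]{Ji26} and \cite[\S3]{BDY26}.

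\section{Preliminaries}
Our terminology is that of \cite{KM98,BCHM10}. Contractions are between normal varieties, and $\N$ is the set of positive integers. A \emph{conic} over a field is a smooth projective geometrically rational curve.

We use Minkowski's theorem on linear forms \cite[Chapter III]{Ca59} as follows. If $\ell_1,\dots,\ell_n$ are linear forms on $\R^n$ and $c_1,\dots,c_n$ are positive numbers with $0<|\det(\ell_1,\dots,\ell_n)|<\prod c_i$, then some nonzero point of $\Z^n$ satisfies $|\ell_i|<c_i$ for all $i$.

\subsection{Valuations and log discrepancies}\label{ss:val}
A \emph{divisorial valuation} of a function field $L/k$ is a valuation $v=\lambda\ord_E$, where $\lambda\in\Q^{>0}$ and $E$ is a prime divisor on a normal variety with function field $L$. We call $v$ \emph{integral} if $\lambda\in\N$, and we identify $E$ with $\ord_E$. The restriction of $v$ to a subfield containing $k$ is trivial or divisorial.

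For a nonzero rational $N$-canonical form $\Omega$ of $L/k$, put
$$A_\Omega(\lambda\ord_E)=\lambda\big(1+\tfrac1N\ord_E\Omega\big).$$
This is the log discrepancy with respect to the sub-pair given by $-\frac1N\Div\Omega$. We have $A_{g\Omega}(v)=A_\Omega(v)+v(g)/N$ for $g\in L^*$. By the ramification formula, $A_\Omega(v')=A_\Omega(v'|_L)$ for every divisorial valuation $v'$ of a finite extension of $L$.

Let $Z$ be a smooth curve with function field $\K$, and let $t$ be a local parameter at a closed point $z$. A nonzero vector $(n,h)\in\Q^r\times\Q^{\ge0}$ defines the \emph{monomial valuation}
$$\sum c_mx^m\longmapsto\min_{c_m\ne0}\{h\ord_zc_m+\langle m,n\rangle\}$$
of $\K(x_1,\dots,x_r)$, which we also denote by $(n,h)$. It is divisorial, and it is integral if $(n,h)\in\Z^{r+1}$. For $\omega=d\log x_1\wedge\dots\wedge d\log x_r\wedge d\log t$, the function $A_\omega$ vanishes on monomial valuations. Conversely, a divisorial valuation centred at $z$ with $A_\omega=0$ is monomial, being an lc place of a log smooth pair.

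Finally, if $T^p+a_1T^{p-1}+\dots+a_p$ has roots $g_1,\dots,g_p$ in a field with a valuation $w$, then the Newton polygon gives
\begin{equation}\label{eq:newton}
\min_iw(g_i)=\min_l w(a_l)/l.
\end{equation}

\subsection{Generalised pairs}
See \cite[\S4]{BZ16} or \cite[\S2]{BC24} for generalised sub-pairs. We change birational models often, so we record only log discrepancies.

\begin{defn}
Let $W\to Z$ be a contraction, $L=k(W)$ and $\K=k(Z)$. Let $(W,B+M)$ be a generalised sub-lc sub-pair, with nef part nef over $Z$, such that $K_W+B+M\sim_\R0/Z$. We call
$$A(\lambda\ord_E)=\lambda\, a(E,W,B+M)$$
a \emph{Calabi-Yau function over $Z$}. A \emph{model} is a normal projective variety $F$ over $\K$ with function field $L$. It is \emph{effective} if $A(P)\le1$ for all prime divisors $P$ on $F$. For a prime divisor $D$ over $Z$, we put
\begin{align*}
\mld_D(A)&=\inf\{A(v)\mid v\text{ is integral and }v|_\K\in\N\cdot\ord_D\},\\
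\lct_D(A)&=\inf\{A(v)\mid v|_\K=\ord_D\}.
\end{align*}
\end{defn}

Contracting divisors on an effective model gives an effective model. Suppose that $Z$ is smooth and contains $D$, that the nef part descends to $W$, and that $W$ is log smooth with respect to $B$ and the pullback $\sum m_iE_i$ of $D$. Then
\begin{equation}\label{eq:snc}
\mld_D(A)=\min A(E_i),\qquad\lct_D(A)=\min A(E_i)/m_i,
\end{equation}
where $E_i$ runs over the components dominating $D$.

\subsection{Generalised canonical bundle formula}\label{ss:cbf}
Suppose that $W\to Z$ factors into contractions $W\to Y\to Z$, and that $B\ge0$. By \cite[Theorem 11.4.4]{CHLX23} (see also \cite{Fi20,JLX22}), the discriminant and moduli parts define a generalised lc pair $(Y,B_Y+M_Y)$, with nef part nef over $Z$, such that $K_Y+B_Y+M_Y\sim_\R0/Z$. By the definition of the discriminant, its Calabi-Yau function is
\begin{equation}\label{eq:cbf}
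A_Y(w)=\min\{A(v)\mid v|_{k(Y)}=w\}.
\end{equation}
We call $A_Y$ the \emph{induced function}. In particular $a(D,Z,B_Z+M_Z)=\lct_D(A)$. Formula \eqref{eq:cbf} still defines a Calabi-Yau function when $B$ is effective only over the generic point of $Y$. Indeed, we can make $B$ effective by adding the pullback of a Cartier divisor on $Y$, and this only adds that divisor to the discriminant.

\subsection{Change of base}\label{ss:base}
Let $A$ and $D$ be as above. Choose $W\to Z$ as in \eqref{eq:snc}, and shrink $Z$ around the generic point of $D$. Restrict $(W,B+M)$ to the inverse image of a general complete intersection curve $Z_0\subseteq Z$, and pick $z\in Z_0\cap D$. By Bertini's theorem, adjunction and \eqref{eq:snc}, we get a Calabi-Yau function $A_0$ over $Z_0$ with
$$\mld_z(A_0)=\mld_D(A),\qquad\lct_z(A_0)=\lct_D(A).$$
Any finite collection of models, morphisms and divisors over $\K$ spreads out over a dense open subset of $Z$, and so restricts to the generic point of $Z_0$. This preserves degrees, multiplicities and log discrepancies. It also preserves the properties of being smooth, effective, or $\theta$-lc Fano. We refer to this procedure as \emph{reducing to a curve}. Over a curve we shrink around $z$ without comment, we write $t$ for a local parameter at $z$, and we consider only valuations centred at $z$ or trivial on $\K$. Every conic over $\K$ is then $\PP^1$, by Tsen's theorem.

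Now let $Z$ be a curve, and let $Z'\to Z$ be a finite cover of degree $p$ by a smooth curve. Crepant pullback gives the Calabi-Yau function $A'(v')=A(v'|_L)$ over $Z'$, and effective models remain effective. Extend a valuation computing $\lct_z(A)$, and let $z'\in Z'$ be the centre of the extension. Then
\begin{equation}\label{eq:cover}
\mld_{z'}(A')\ge\mld_z(A),\qquad\lct_{z'}(A')\le p\lct_z(A).
\end{equation}

\subsection{Fano type contractions}
We need the following three results.
\begin{itemize}
\item[(F1)] For fixed $r$ and $\theta>0$, the $\theta$-lc Fano varieties of dimension $r$ form a bounded family \cite[Theorem 1.1]{Bi21}.
\item[(F2)] Let $W$ be of Fano type over a curve $Z\ni z$. Let $(W,T)$ be lc, with $T$ reduced and $-(K_W+T)$ nef over $Z$. Then over a neighbourhood of $z$ there is an lc pair $(W,\Lambda)$ with $\Lambda\ge T$ and $n_0(K_W+\Lambda)\sim0$, where $n_0\in\N$ depends only on $\dim W$ \cite[Theorem 1.8]{Bi19}.
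\item[(F3)] Let $\mathcal F\to S$ be a dominant morphism of projective varieties, and let $\mathcal L\subsetneq\mathcal F$ be closed. Then there are projective birational morphisms $\mathcal X\to\mathcal F$ and $S'\to S$, and a compatible toroidal morphism $(\mathcal X,\mathcal D)\to(S',\mathcal E)$ of reduced log smooth pairs, such that $\mathcal X\setminus\mathcal D$ maps isomorphically onto an open subset of $\mathcal F\setminus\mathcal L$ \cite[Theorem 1.1]{ADK13}.
\end{itemize}

The next lemma is a standard perturbation, similar to \cite[Lemma 3.2]{BC24}.

\begin{lem}\label{lem:approx}
Let $A$ be a Calabi-Yau function over a curve $Z\ni z$, with an effective model $F$ of Fano type. Then there are pluricanonical forms $\Omega_i$ and numbers $\lambda_i\to0$ such that the functions $A_i=A_{\Omega_i}$ satisfy
\begin{itemize}
\item $A_i>0$, and $F$ is effective for $A_i$,
\item $A_i\ge(1-\lambda_i)A$, and
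\item $A_i(v)\to A(v)$ for every $v$.
\end{itemize}
In particular, $\mld_z(A_i)\to\mld_z(A)$ and $\lct_z(A_i)\to\lct_z(A)$.
\end{lem}
\begin{proof}
Represent $A$ by $(W,B+M)$, where $W$ is smooth, the nef part descends to $W$, and the generic fibre $W_\K$ maps to $F$. Pull back a klt log Fano $\Q$-pair from $F$ and apply Kodaira's lemma. We get $\Q$-divisors $\Delta$ and $H$ on $W$ such that $H$ is ample over $Z$, $K_W+\Delta+H\sim_\Q0$, $(W_\K,\Delta_\K)$ is sub-klt, and the pushdown of $\Delta_\K$ to $F$ is effective. After subtracting a large multiple of the fibre over $z$, we may assume that $(W,\Delta)$ is sub-klt. Let $A_\Delta$ and $A_W$ be the log discrepancy functions of $(W,\Delta)$ and $(W,0)$. Then $A_\Delta\ge3cA_W$ for some $c>0$.

For $\lambda\in(0,1)$, choose $0\le G\sim_\R(1-\lambda)M+\lambda H/Z$ with simple normal crossing support and coefficients at most $\lambda c$. Then $v(G)\le\lambda cA_W(v)$ for all $v$. Put $B'=(1-\lambda)B+\lambda\Delta+G$, so that $K_W+B'\sim_\R0$. Replace $B'$ by a $\Q$-divisor with the same support and signs, such that $K_W+B'\sim_\Q0$ and log discrepancies change by at most $\lambda cA_W$. The log discrepancy function $A'$ of $(W,B')$ now comes from a pluricanonical form, $F$ is effective for it, and
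$$\lambda cA_W\le A'-(1-\lambda)A\le\lambda(A_\Delta+cA_W).$$
Let $\lambda$ tend to zero.
\end{proof}

\subsection{Discs}
Let $w$ be a divisorial valuation of a function field $L$, and fix an extension of $w$ to $\overline L$. For $c\in\overline L$ and $\rho\in\Q$, define
$$w_{c,\rho}\Big(\sum a_i(y-c)^i\Big)=\min_i\{w(a_i)+i\rho\}.$$
This valuation depends only on the \emph{disc} $\{c'\in\overline L\mid w(c'-c)\ge\rho\}$. Its restriction to $L(y)$ is divisorial, and is integral if $w$ is integral, $c\in L$ and $\rho\in\Z$. Every divisorial valuation of $L(y)$ extending $w$ has this form. Indeed, extend it to $\overline L(y)$ compatibly with $w$. Some function has residue transcendental over the residue field of $w$. Factoring this function shows that some $(y-c)/a$ has the same property, which characterises $w_{c,w(a)}$.

Let $\eta$ be a canonical form of $L$, let $R=r_0\prod_{i=1}^p(y-c_i)\in L[y]$, and let $\Omega=(\eta\wedge dy)^N/R$. Working over a finite extension with the coordinate $(y-c)/a$, where $w(a)=\rho$, we get
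\begin{equation}\label{eq:disc}
\begin{split}
A_\Omega(w_{c,\rho})&=A_\eta(w)+\rho-\tfrac1Nw_{c,\rho}(R),\\
w_{c,\rho}(R)&=w(r_0)+\sum_i\min\{\rho,w(c-c_i)\}.
\end{split}
\end{equation}

\begin{lem}\label{lem:disc}
Let $\mu_0$ be an integer with $p/2\le\mu_0<p$, and assume that no root of $R$ has multiplicity greater than $\mu_0$. For an integer $\mu\in[\mu_0,p]$, put
$$m_\mu(w)=\sup\{w_{c,\rho}(R)-\mu\rho\mid c\in\overline L,\ \rho\in\Q\}.$$

{\rm(1)} There is $c\in L$, depending on $w$ but not on $\mu$, such that each of these suprema is attained with centre $c$. If $R$ has a root in $L$ of multiplicity at least $p-\mu_0$, we can take $c$ to be this root.

{\rm(2)} For each $\mu$ there are finitely many $a_1,a_2,\ldots\in L$, independent of $w$, such that $m_\mu(w)=\min_lw(a_l)/l$.
\end{lem}
\begin{proof}
We count roots with multiplicity. For $\mu<p$, any two discs containing more than $\mu$ roots meet, so they are nested. Each contains two distinct roots. Hence there is a smallest such disc $D_\mu$. Put $D_p=D_{p-1}$. All these discs contain $D_{\mu_0}$.

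By uniqueness, $D_{\mu_0}$ is stable under the decomposition group of $w$. Take a root in $D_{\mu_0}$ and average its orbit. The average lies in the henselisation of $L$, and it lies in $D_{\mu_0}$ because $w$ is trivial on $\Q$. As $L$ is dense in its henselisation, $D_{\mu_0}$ contains some $c\in L$. It also contains every root of multiplicity at least $p-\mu_0$.

Fix $\mu$ and put $\nu=p-\mu\le\mu$. For each collection $\pi$ of $\nu$ disjoint ordered pairs of distinct indices, put $g_\pi=r_0\prod_{(i,j)\in\pi}(c_i-c_j)$. For all $c'$ and $\rho$ we have
\begin{equation}\label{eq:pair}
\min\{\rho,w(c'-c_i)\}+\min\{\rho,w(c'-c_j)\}\le\rho+w(c_i-c_j).
\end{equation}
Each of the $p-2\nu$ unpaired roots contributes at most $\rho$ to \eqref{eq:disc}. So $w_{c',\rho}(R)-\mu\rho\le w(g_\pi)$.

We find $\pi$ giving equality for the disc $D_\mu$, with centre $c$ and parameter $\rho$. At most $\nu$ roots lie outside $D_\mu$. Those inside fall into classes under the relation $w(c_i-c_j)>\rho$, and each class has at most $\mu$ elements by minimality. List the outside roots first, and then the classes one after another. Pair $i$ with $i+\mu$ for $1\le i\le\nu$. All roots with index greater than $\nu$ lie in $D_\mu$, and no pair lies in a single class. So each unpaired root contributes exactly $\rho$, and \eqref{eq:pair} is an equality for each pair.

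Thus $m_\mu(w)=\min_\pi w(g_\pi)$, and the supremum is attained at $D_\mu$. This proves (1). For (2), apply \eqref{eq:newton} to $\prod_\pi(T-g_\pi)\in L[T]$.
\end{proof}

\section{Proof of main results}
We deduce Theorem \ref{thm:main} from a statement about generalised pairs which involves only one divisor over $Z$.

\begin{thm}\label{thm:generalised}
For each $d\in\N$ there is $\epsilon_0(d)\in(0,1)$ such that the following holds for all $\epsilon\in(0,\epsilon_0(d)]$. Let $f:X\to Z$ be a contraction, let $(X,B+M)$ be a generalised lc pair with nef part nef over $Z$, and let $D$ be a prime divisor over $Z$. Suppose that
\begin{itemize}
\item $\dim X-\dim Z=d$,
\item $K_X+B+M\sim_\R0/Z$,
\item the general fibres of $f$ are rationally connected, and
\item the Calabi-Yau function $A$ of $(X,B+M)$ satisfies $\mld_D(A)\ge\epsilon$.
\end{itemize}
Then $\lct_D(A)\ge\delta_d(\epsilon)$.
\end{thm}

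In the next four lemmas, $A$ is a Calabi-Yau function over $Z$, $\K=k(Z)$, and $D$ is a prime divisor over $Z$. We assume that $\mld_D(A)\ge\epsilon$ for some $\epsilon\in(0,1]$, and we write $\delta=\lct_D(A)$. Note that $\delta>0$ by \eqref{eq:snc}.

We begin with relative dimension one. For $s=1$, part (1) below is the bound $\epsilon^2/2$ of \cite{Ch22}.

\begin{lem}\label{lem:curve}
Suppose that a conic $C$ is an effective model for $A$.

{\rm(1)} Let $s\in[0,1]$. If $s=1$, or if $C$ has a $\K$-point $P$ with $A(P)\le s$, then $\delta\ge\epsilon^2/(1+s)$.

{\rm(2)} Let $\epsilon\le\sigma\le1/5$. If the closed points $P\in C$ with $A(P)\le\sigma$ have total degree at least two, then $\delta\ge\epsilon^2/(4\sigma)$.

{\rm(3)} If $Z$ is a curve, $D=z$, and $C=\PP^1$ has coordinate $x$, then $\delta$ is the infimum of $A((\ord_z)_{c,\alpha})$ over $c\in\K$ and $\alpha\in\Q$.
\end{lem}
\begin{proof}
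Reduce to a curve. In (1), choose the coordinate $x$ so that $A(\infty)\le s$. By Lemma \ref{lem:approx}, it suffices to prove (1) and (3) when $A=A_\Omega>0$ and $s=A(\infty)$. Then
$$\Omega=(d\log t\wedge dx)^N/R,$$
where $R\in\K[x]$ has degree $N(1+s)$ and its roots have multiplicity less than $N$. Lemma \ref{lem:disc} with $\mu=\mu_0=N$ gives $c\in\K$ and $\alpha\in\Q$ such that $A((\ord_z)_{c,\alpha})=\delta$. This proves (3).

Translate $x$ so that $c=0$. By \eqref{eq:disc}, the slopes of $\rho\mapsto A(\rho,1)$ lie in $[-s,1]$. So for $(n,h)\in\Z\times\N$ we have
$$\epsilon\le A(n,h)\le\max\{h\delta+(n-\alpha h),\ h\delta-s(n-\alpha h)\}.$$
These two linear forms have determinant $\pm(1+s)\delta$. If $(1+s)\delta<\epsilon^2$, both have absolute value less than $\epsilon$ at some nonzero point of $\Z^2$. At this point $h\ne0$, as $\epsilon\le1$. Changing sign we may assume $h>0$, a contradiction. This proves (1).

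In (2) the total degree is exactly two, because the boundary on $C$ has degree at most two. By \eqref{eq:cover}, it suffices to show $\delta\ge\epsilon^2/(2\sigma)$ when the two points are $0$ and $\infty$. We show this for all $\sigma\in[\epsilon,1/2)$, so we may again assume that $A=A_\Omega>0$. Now $0$ is a root of $R$ of multiplicity at least $N(1-\sigma)\ge\deg R-N$. Hence we can take $c=0$, and the slopes lie in $[-\sigma,\sigma]$. Repeat the argument with the forms $h\delta\pm\sigma(n-\alpha h)$, using $\epsilon\le\sigma$ to exclude $h=0$.
\end{proof}

\begin{lem}\label{lem:bounded}
Suppose that $A$ has an effective model $F$ which is a $\theta$-lc Fano variety of dimension $r$, where $\theta>0$. Then $\delta\ge c\epsilon^{r+1}$ for some $c>0$ depending only on $r,\theta$.
\end{lem}
\begin{proof}
Here \emph{bounded} means bounded in terms of $r,\theta$. Reduce to a curve. By Lemma \ref{lem:approx}, we may assume that $A=A_\Omega>0$ for an $N$-canonical form $\Omega$. Choose $f:W\to Z$ such that $W_\K$ maps to $F$. Put $B=-\frac1N\Div_W\Omega$, and let $E$ be the sum of the horizontal prime divisors which are exceptional over $F$. We may assume that $W$ is log smooth with respect to $B$, $E$ and $f^*z$. The divisor $B_F$ induced on $F$ is effective, and $B_F\sim_\Q-K_F$. Let $T$ be a component of $f^*z$ computing $\delta$.

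\medskip
\textbf{Step 1: $T$ is an lc place of a bounded complement.}
Take a rational $\delta'<\delta$ close to $\delta$. Write $\Gamma=B+\delta'f^*z$ as the difference $\Gamma^+-\Gamma^-$ of its positive and negative parts. Then $T$ is a component of $\Gamma^+$. For small rational $\gamma>0$, the pair $(W,\Gamma^++\gamma E)$ is klt. Its boundary is big over $Z$ because $B_F$ is ample. Moreover,
$$K_W+\Gamma^++\gamma E\sim_\Q G:=\Gamma^-+\gamma E.$$
By \cite{BCHM10}, this pair has a good minimal model $W'$ over $Z$, and only components of $G$ are contracted. In particular, $T$ and all prime divisors of $F$ appear on $W'$.

The pushdown $G'$ is semiample over $Z$, and $G_\K$ is exceptional over $F$. So $G'$ is vertical, and hence is a multiple of the fibre. It does not contain $T$, so $G'=0$. Thus $(W',\Gamma')$ is a klt pair with $\Gamma'$ big over $Z$ and $K_{W'}+\Gamma'\sim_\Q0$. Therefore $W'$ is of Fano type over $Z$.

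Let $\Theta'$ be the pushdown of $B+\delta f^*z$. Then $(W',\Theta')$ is an lc pair, $K_{W'}+\Theta'\sim_\Q0$, and $T$ has coefficient one in $\Theta'$. Run an MMP over $Z$ on $-(K_{W'}+T)\sim_\Q\Theta'-T$. It does not contract $T$, and it ends with an lc pair $(W'',T)$ such that $-(K_{W''}+T)$ is nef over $Z$. Let $\Lambda''\ge T$ be given by (F2). Its crepant transform on $W'$ is effective, by the negativity lemma. So the induced divisor $\Lambda_F$ on $F$ is effective, $n_0\Lambda_F$ is integral, and $\Lambda_F\sim_\Q-K_F$.

\medskip
\textbf{Step 2: $T$ is monomial in functions of bounded degree.}
By (F1), a bounded multiple $H$ of $-K_F$ embeds $F$ in a projective space of bounded dimension over $\K$, with $F$ and $\Supp\Lambda_F$ of bounded degree. We claim that there are $g_1,\dots,g_r\in\K(F)$, each a quotient of two homogeneous polynomials of bounded degree, such that
$$\omega=d\log g_1\wedge\dots\wedge d\log g_r\wedge d\log t$$
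is nonzero and $A_\omega(T)=0$.

The couple $(F,\Supp\Lambda_F)$ is the fibre over a $\K$-point of one of finitely many embedded flat families $(\mathcal F,\mathcal L)\to S$ defined over $k$. Here we may take $S$ to be a variety and the fibres of $\mathcal F$ to be geometrically integral. By noetherian induction, it suffices to treat the $\K$-points of some dense open subset $S^\circ\subseteq S$.

Compactify the family and apply (F3). The resulting morphism $(\mathcal X,\mathcal D)\to(S',\mathcal E)$ is toroidal, hence smooth in the sense of logarithmic geometry \cite{Ka89,Og18}. So we can cover $\mathcal X$ by finitely many open sets, on each of which $\Omega^{\log}_{\mathcal X/S'}$ has a basis $d\log g_1,\dots,d\log g_r$. We view these finitely many $g_i$ as rational functions on $\mathcal F$. Choose $S^\circ$ so that it is an open subset of both $S$ and $S'\setminus\mathcal E$, and so that over it
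\begin{itemize}
\item the fibres of $\mathcal X$ are smooth and birational to those of $\mathcal F$, and
\item each $g_i$ is a quotient of two fixed homogeneous polynomials which vanish identically on no fibre.
\end{itemize}

Our $\K$-point extends to a morphism $Z\to S'$ sending $Z\setminus\{z\}$ into $S^\circ$. This is a morphism of log schemes $(Z,z)\to(S',\mathcal E)$. Let $(U,D_U)$ be the base change of $(\mathcal X,\mathcal D)$ in the category of fine saturated log schemes. It is proper and logarithmically smooth over $(Z,z)$, it has generic fibre $\mathcal X_\K$, and $\Omega^{\log}_{U/Z}$ is the pullback of $\Omega^{\log}_{\mathcal X/S'}$. In particular, $(U,D_U)$ is toroidal, hence lc, and $D_U$ contains the reduced fibre over $z$.

The crepant transform $\Lambda_U$ of $\Lambda''$ is supported in $D_U$ and has coefficients at most one. So $\Lambda_U\le D_U$, and
$$0\le a(T,U,D_U)\le a(T,U,\Lambda_U)=0.$$
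The generic point of the centre of $T$ on $U$ maps into one of the chosen open sets. The corresponding form $\omega$ generates $\mathcal O_U(K_U+D_U)$ at that point. Hence $A_\omega(T)=a(T,U,D_U)=0$, as claimed.

The $g_i$ are algebraically independent over $\K$, since $\omega\ne0$. By \S\ref{ss:val}, the valuation $\ord_T/\ord_T(t)$ restricts to a monomial valuation $(\alpha,1)$ of $\K(g)=\K(g_1,\dots,g_r)$.

\medskip
\textbf{Step 3: a Lipschitz estimate.}
Write $\Omega=\varphi\,\omega^N$ with $\varphi\in\K(F)$. The poles of $\omega$ on $F$ are simple and lie along zeros and poles of the $g_i$. As $\Div_F\omega$ is a canonical divisor, both its negative and its positive part have bounded degree. Since $\Div_F\varphi=-NB_F-N\Div_F\omega$, the polar divisor of $\varphi$ has degree $O(N)$, with a bounded implied constant.

Take a resolution $\pi:F'\to F$ on which $\varphi$ and the $g_i$ define morphisms to $\PP^1$. Their polar divisors $G_\varphi$ and $G_i$ are nef, and $b\pi^*H-G_i$ is linearly equivalent to an effective divisor for a bounded $b$. Hence $e:=[\K(F):\K(g)]=G_1\cdots G_r$ is bounded, and
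$$G_\varphi\cdot\prod_{j\ne i}G_j\le b^{r-1}G_\varphi\cdot(\pi^*H)^{r-1}=O(N).$$
The image of $F'$ in $(\PP^1)^{r+1}$ is therefore a hypersurface with an irreducible equation $\sum_{l=0}^pR_l(g)\varphi^{p-l}=0$ in which every $R_l$ has degree $O(N)$.

For a monomial valuation $w=(n,h)$ of $\K(g)$ with $h>0$, let $\psi(n,h)$ be the minimum of $A(v)$ over the extensions $v$ of $w$ to $\K(F)$. Such $v$ have $A_\omega(v)=0$, so $A(v)=v(\varphi)/N$. By \eqref{eq:newton},
$$\psi(n,h)=\min_{l\ge1}\frac{w(R_l)-w(R_0)}{lN}.$$
Thus $\psi$ is homogeneous, and it is Lipschitz in $n$ with a bounded constant $C\ge1$ for the maximum norm. Also $\psi(\alpha,1)=\delta$. If $w$ is integral, then each extension becomes integral after multiplication by a positive integer at most $e$. So for all $(n,h)\in\Z^r\times\N$,
$$\epsilon/e\le\psi(n,h)\le h\delta+C\max_i|n_i-\alpha_ih|.$$
Consequently no nonzero point of $\Z^{r+1}$ satisfies $|h\delta|<\epsilon/(2e)$ and $|n_i-\alpha_ih|<\epsilon/(2eC)$ for all $i$. Minkowski's theorem gives $\delta\ge\epsilon^{r+1}/((2e)^{r+1}C^r)$.
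\end{proof}

We turn to two consecutive steps of relative dimension one. By a \emph{ruled model} we mean a smooth effective model $F$ of dimension two, together with a morphism onto a conic $C$ whose generic fibre is a conic. We write $A_C$ for the function induced on $\K(C)$. The model $C$ is effective for $A_C$, and $\lct_D(A_C)=\delta$.

\begin{lem}\label{lem:nosection}
Let $\sigma\in(0,1]$. Suppose that $A$ has a ruled model $F\to C$ such that $A(P)\ge\sigma$ for all prime divisors $P\subset F$ dominating $C$. Then $\delta\ge c\epsilon^3$ for some $c>0$ depending only on $\sigma$.
\end{lem}
\begin{proof}
Reduce to a curve. After an MMP over $C$, we may assume that $-K_F$ is ample over $C$. Over $\overline\K$ we have $-K_F\equiv\sum b_iB_i+M$, where the $B_i$ are distinct prime divisors, $b_i>0$, and $M$ is nef. If $K_F\cdot B_i>0$, then $B_i$ is horizontal. In that case $b_i\le1-\sigma$, and adjunction gives
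$$0\ge(K_F+b_iB_i)\cdot B_i\ge\sigma K_F\cdot B_i-2.$$
The horizontal coefficients add up to at most two, and $-K_F\cdot M\ge0$. So $K_F^2\ge-4/\sigma$, and there are at most $8+4/\sigma$ singular geometric fibres.

After an extension of $\K$ of degree bounded in terms of $\sigma$, we can contract one component of each singular fibre. We obtain an effective model which is geometrically a Hirzebruch surface $\mathbb F_n$. If $n\ge1$, its negative section $S$ has coefficient $b\le1-\sigma$ and satisfies $(K_{\mathbb F_n}+bS)\cdot S\le0$. Hence $n\le2/\sigma$. The anticanonical model is then an effective model which is a $\sigma$-lc Fano surface. Apply Lemma \ref{lem:bounded} and \eqref{eq:cover}.
\end{proof}

The next lemma is the key to the exact constant.

\begin{lem}\label{lem:key}
Suppose that $A$ has a ruled model $F\to C$ with a section $S$ such that $s:=A(S)$ satisfies $\epsilon\le s\le10^{-3}$. Let $s'\in[0,1]$, and assume that $s'=1$ or that $C$ has a $\K$-point $P$ with $A_C(P)\le s'$. Then
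$$(1+s')\,\delta\ge\frac{\epsilon^4(1+s)^2}{(1+\epsilon)^4}.$$
\end{lem}
\begin{proof}
We will show that whenever $\epsilon,s\in(0,1/20)$,
\begin{equation}\label{eq:three}
(1+s')\delta\ge\min\left\{\frac{25\epsilon^4}{16},\ \frac{\epsilon^3}{800},\ \frac{s\epsilon^3(1+s+4\epsilon)^2}{(1+s)^2(1+5s)^2}\right\}.
\end{equation}
This implies the lemma. Indeed, for $\epsilon\le s\le10^{-3}$ the first two terms are at least $\epsilon^4(1+s)^2$. The ratio of the third term to $\epsilon^4(1+s)^2/(1+\epsilon)^4$ equals one at $s=\epsilon$, and its logarithmic derivative in $s$ is at least $1/s-14>0$.

\medskip
\textbf{Step 1: coordinates.}
Reduce to a curve, and identify $C$ with $\PP^1$ so that $A_C(\infty)\le s'$. Run an MMP on $F$ over $C$. As there is a section, we may assume that $F$ is a Hirzebruch surface. The right side of \eqref{eq:three} is continuous, and $A_C(\infty)$ is computed by a single valuation of $\K(F)$. So by Lemma \ref{lem:approx} we may assume that $A=A_\Omega>0$ and $s'=A_C(\infty)$.

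Removing $S$ and the fibre over $\infty$ leaves an affine plane. Choose coordinates $x,y$ on it, with $x$ the coordinate on $C$. Then
$$\Omega=(d\log t\wedge dx\wedge dy)^N/R,\qquad R\in\K[x,y],\quad\deg_yR=N(1+s),$$
and we may assume that $5$ divides $N$. Lemma \ref{lem:curve} (1), applied to the generic fibre of $F\to C$, gives
\begin{equation}\label{eq:e}
\mld_z(A_C)\ge e:=\frac{\epsilon^2}{1+s}.
\end{equation}

Suppose that $R\in\K(x)[y]$ has a root of multiplicity greater than $4N/5$. Lemma \ref{lem:curve} (2), applied to this root and $S$, improves \eqref{eq:e} to $\mld_z(A_C)\ge5\epsilon^2/4$. Lemma \ref{lem:curve} (1) for $A_C$ then gives $(1+s')\delta\ge25\epsilon^4/16$. So we may assume that there is no such root. Then Lemma \ref{lem:disc} applies over $\K(x)$ with $\mu_0=4N/5$.

Fix $\delta'>\delta$. By Lemma \ref{lem:curve} (3), after translating $x$ there is a monomial valuation $p_0=(\alpha,1)$ of $\K(x)$ with $A_C(p_0)\le\delta'$. It suffices to prove \eqref{eq:three} with $\delta'$ in place of $\delta$. The monomial valuations $p_\pm=(\pm1,0)$ are the points $0$ and $\infty$ of $C$. Thus $A_C(p_+)\le1$ and $A_C(p_-)=s'$.

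\medskip
\textbf{Step 2: convexity.}
Let $I=[-1/5,s]\cap\frac1N\Z$. For $\tau\in I$ and a monomial valuation $w=(n,h)$, put
$$\Phi(w,\tau)=\min_{c,\rho}\{A(w_{c,\rho})+\tau\rho\}=n-\tfrac1Nm_{N(1+\tau)}(w).$$
The second equality is \eqref{eq:disc}. Note that $\Phi(w,0)=A_C(w)$.

The elements $a_l$ of Lemma \ref{lem:disc} (2) lie in $\K[x]$, because $m_\mu(w')\ge w'_{0,0}(R)\ge0$ whenever $w'$ is the valuation of a closed point of $\mathbb A^1_\K$. Hence $\Phi(\cdot,\tau)$ is the maximum of finitely many linear forms in $(n,h)$.

Let $\rho_0,\rho_+,\rho_-$ be values of $\rho$ at which $\Phi(\cdot,0)$ is attained for $p_0,p_+,p_-$ respectively. Define functions $a$ and $\beta$ on the half-plane $h\ge0$ as follows. Both are linear on the cone spanned by $p_0,p_+$ and on the cone spanned by $p_0,p_-$. At $p_0,p_+,p_-$, the function $a$ takes the values $\delta',1,s'$, and $\beta$ takes the values $\rho_0,\rho_+,\rho_-$. Explicitly,
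$$a=\max\{\ell_+,\ell_-\},\qquad\ell_+=h\delta'+(n-\alpha h),\qquad\ell_-=h\delta'-s'(n-\alpha h).$$
We have
\begin{equation}\label{eq:major}
\Phi(w,\tau)\le a(w)+\tau\beta(w)\qquad(\tau\in I).
\end{equation}
Indeed, this holds at $p_0,p_+,p_-$ by construction, and hence everywhere by convexity and homogeneity.

Put $\kappa=-(\rho_++\rho_-)/(1+s')$. Then $\beta+\kappa a$ takes opposite values at $p_+$ and $p_-$, so it is a linear form $\ell$. Moreover, for $\tau\in I$,
$$0\le\Phi(p_+,\tau)+\Phi(p_-,\tau)\le(1+s')(1-\tau\kappa).$$
Taking $\tau=-1/5$ and $\tau=s$, we get $-5\le\kappa\le1/s$.

\medskip
\textbf{Step 3: a constraint on lattice points.}
Let $\xi=\ell(n,h)-m$, a linear form in $(n,h,m)$. We claim that for every real $s^*\ge s$ and every $(n,h,m)\in\Z^3$ with $h>0$,
\begin{equation}\label{eq:lattice}
\epsilon\le\max\{(1-s^*\kappa)a+s^*\xi,\ (5+\kappa)a-\xi-4e\}.
\end{equation}

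Fix $w=(n,h)$, and write $a,\beta$ for $a(w),\beta(w)$. Let $c\in\K(x)$ be the centre given by Lemma \ref{lem:disc} (1), and put $G(\rho)=A(w_{c,\rho})$. The valuation $w_{c,m}$ is integral, so $G(m)\ge\epsilon$. By \eqref{eq:disc}, $G$ is convex and piecewise linear, with slopes in $[-s,1]\cap\frac1N\Z$. The function $\Psi(\tau)=\inf_\rho\{G(\rho)+\tau\rho\}$ is concave, and it agrees with $\Phi(w,\tau)$ on $I$. By \eqref{eq:e} and \eqref{eq:major}, we have $e\le\Psi(0)\le a$.

Let $-\tau$ be a one-sided slope of $G$ at $m$. Then $\tau\in[-1,s]$ and $G(m)=\Psi(\tau)-\tau m$. If $\tau\ge-1/5$, then $\Psi(\tau)\le a+\tau\beta$ by \eqref{eq:major}. If $\tau<-1/5$, put $\lambda=-1/(5\tau)\in(0,1)$. Concavity gives
$$\lambda\Psi(\tau)+(1-\lambda)e\le\Psi(-1/5)\le a-\beta/5.$$
In both cases we obtain
$$G(m)\le a+\tau(\beta-m)+\max\{0,-5\tau-1\}\,(a-e).$$
The right side is a convex function of $\tau\in[-1,s^*]$. Evaluating it at the endpoints gives
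$$\epsilon\le\max\{a+s^*(\beta-m),\ 5a-4e-(\beta-m)\}.$$
This is \eqref{eq:lattice}, because $\beta-m=\xi-\kappa a$.

\medskip
\textbf{Step 4: Minkowski's theorem.}
The forms $\xi,\ell_+,\ell_-$ have determinant $\pm(1+s')\delta'$.

Suppose that $|\kappa|\le5$. With $s^*=s$, inequality \eqref{eq:lattice} gives $\epsilon\le10a+|\xi|$ when $h>0$. So any lattice point with $|\ell_\pm|<\epsilon/20$ and $|\xi|<\epsilon/2$ has $h=0$, and then $n=m=0$. Hence $(1+s')\delta'\ge\epsilon^3/800$.

Suppose that $5\le\kappa\le1/s$. Take $s^*=1/\kappa$, and consider a lattice point with
$$|\xi|<\kappa\epsilon,\qquad|(5+\kappa)\ell_\pm-\xi|<\epsilon+4e.$$
By \eqref{eq:lattice} and symmetry, $h=0$. Subtracting the last two forms gives $(5+\kappa)(1+s')|n|<2$, so $n=0$. Then $|m|<1$, so the point is zero. Therefore
$$(1+s')\delta'\ge\frac{\kappa}{(5+\kappa)^2}\,\epsilon(\epsilon+4e)^2\ge\frac{s}{(1+5s)^2}\,\epsilon(\epsilon+4e)^2,$$
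since $\kappa/(5+\kappa)^2$ decreases for $\kappa\ge5$. The last expression is the third term in \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generalised}]
\textbf{Step 1: a tower of Mori fibre spaces.}
Put $Y_0=X$ and $A_0=A$. Suppose that we have a contraction $Y_{j-1}\to Z$ with rationally connected general fibres of positive dimension, and a generalised lc pair on $Y_{j-1}$ defining a Calabi-Yau function $A_{j-1}$ over $Z$.

Take a $\Q$-factorial generalised dlt model \cite[Lemma 4.5]{BZ16}. Its underlying variety is klt. By \cite[Corollary 1.4.3]{BCHM10}, we can extract exactly the divisors whose log discrepancy with respect to this variety is less than $1/2$. We get a $\Q$-factorial $\frac12$-lc variety $Y'\to Y_{j-1}$, all of whose exceptional divisors have $A_{j-1}<1/2$.

Call the index $j$ \emph{special} if $K_{Y'}$ is pseudo-effective over $Z$. In that case, replace $Y'$ by a $\Q$-factorial terminalisation. Its canonical divisor is not pseudo-effective over $Z$, because the general fibres are terminal and uniruled. In either case the crepant boundary on $Y'$ is effective, and a $K_{Y'}$-MMP over $Z$ ends with a Mori fibre space $X_j\to Y_j$. Its generic fibre $F_j$ is a $\frac12$-lc Fano variety, of dimension $r_j$ say. It is an effective model for $A_{j-1}$, viewed as a Calabi-Yau function over $Y_j$.

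By \S\ref{ss:cbf}, $Y_j$ carries a generalised lc pair defining the induced function $A_j$. The general fibres of $Y_j\to Z$ are rationally connected. We continue until $Y_l\to Z$ is birational. Put $e_j=\mld_D(A_j)$. Then
$$r_1+\dots+r_l=d,\qquad e_0\ge\epsilon,\qquad e_l=\lct_D(A).$$

\medskip
\textbf{Step 2: two properties of the tower.}

(a) \emph{If $j$ is special, then $\dim Y_{j-1}-\dim Z\ge2$, and $A_{j-1}(P)\ge1/2$ for all prime divisors $P$ on $F_j$.}

Let $(Y',B'+M')$ be the generalised pair on the $\frac12$-lc model, before terminalisation. The general fibre over $Z$ is not $\PP^1$, which gives the first assertion. On this fibre $K_{Y'}$, $B'$ and $M'$ are pseudo-effective, and their sum is numerically trivial. So $B'=0$ and $M'\equiv0$ there. On a high resolution, the pullback of $M'$ minus the nef part is effective by the negativity lemma. It is anti-nef on the general fibre, so it vanishes there. Thus $A_{j-1}(P)=a(P,Y',0)\ge1/2$ for every $P$ dominating $Z$.

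(b) \emph{If $r_j=r_{j+1}=1$ and $j+1$ is not special, then $A_{j-1}$, viewed over $Y_{j+1}$, has a ruled model $F\to F_{j+1}$ with generic fibre $F_j$.}

Let $P$ be a closed point of $F_{j+1}$. Either $P$ is a divisor on $Y_j$, or $A_j(P)<1/2$. In both cases some prime divisor lying over $P$ has $A_{j-1}\le1$. In the first case we take a divisor on $X_j$. In the second we use Lemma \ref{lem:curve} (1) with $\epsilon=s=1$. Hence there is a smooth model $F\to F_{j+1}$ on which every fibre has a component with $A_{j-1}\le1$.

Write $K_F+B^+-B^-+M_F\equiv0$, where $B^+$ and $B^-$ are the positive and negative parts of the crepant boundary, and $M_F$ is nef. The divisor $B^-$ is vertical and its support contains no whole fibre. So if $B^-\ne0$, then $(B^-)^2<0$, and some component $E$ of $B^-$ has $B^-\cdot E<0$. Then $K_F\cdot E<0$ and $E^2<0$, so we can contract $E$ and obtain a smooth surface over $F_{j+1}$. Repeating this, we reach $B^-=0$.

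\medskip
\textbf{Step 3: the cases which are far from extremal.}
We apply the lemmas over $Y_j$ or $Y_{j+1}$, to every prime divisor lying over $D$. For example, if $e_{j-1}\ge\eta$ with $\eta\in(0,1]$, then Lemma \ref{lem:bounded} gives $e_j\ge c\eta^{r_j+1}$, where $c\in(0,1]$ depends only on $d$. Note that $\delta_d(\epsilon)\le\epsilon^{2^d}$.

If some $r_j\ge2$, then $\prod(r_j+1)\le3\cdot2^{d-2}$. Therefore
\begin{equation}\label{eq:gain}
e_l\ge c'\epsilon^{3\cdot2^{d-2}}
\end{equation}
for some $c'>0$ depending only on $d$. This exceeds $\epsilon^{2^d}$ if $\epsilon_0(d)$ is small. So we may assume that $l=d$ and that all $F_j$ are conics. By Lemma \ref{lem:curve}, $e_{j-1}\ge\eta$ now implies $e_j\ge\eta^2/2$.

For $j<d$, let $s_j$ be the minimum of $A_{j-1}$ over the closed points of $F_j$, and let $P_j$ be a point attaining it. Put $s_d=1$ and $\sigma=\min\{10^{-3},2^{-2^d}\}$. We require $\epsilon_0(d)\le\sigma$.

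Suppose that $s_j\ge\sigma$ for some $j<d$, and take the largest such $j$. By (a), $j+1$ is not special. By (b) and Lemma \ref{lem:nosection}, $e_{j-1}\ge\eta$ implies $e_{j+1}\ge c''\eta^3$, where $c''>0$ depends only on $d$. So \eqref{eq:gain} holds again, with a different $c'$. Thus we may assume that $s_j<\sigma$ for all $j<d$. By (a), no index is special.

Suppose that $P_j$ has degree at least two for some $j<d$. By Lemma \ref{lem:curve} (2), at the $j$-th step we can replace $\eta^2/2$ by $\eta^2/(4\sigma)$, provided $\eta\le\sigma$. Starting from $\epsilon$, all the successive lower bounds are at most $\sigma$. We get
$$e_d\ge(2\sigma)^{-1}\,2^{1-2^d}\epsilon^{2^d}\ge\epsilon^{2^d}.$$
So we may assume that every $P_j$ is a rational point of $F_j$.

\medskip
\textbf{Step 4: the sharp induction.}
Let $u_j$ be as in \eqref{eq:delta}, and put $\lambda_j=\min\{1,e_ju_{j+1}\}\in(0,1]$. Thus $\lambda_j<1$ exactly when $e_j$ falls below $1/u_{j+1}$, and $\lambda_0=1$. We claim that
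\begin{equation}\label{eq:induction}
(1+s_j)\,e_j\,u_j^2\ge\lambda_{j-1}^{-2}\qquad(1\le j\le d).
\end{equation}

For $j=1$ this is Lemma \ref{lem:curve} (1). Assume it for some $j<d$. If $\lambda_j=1$, then $e_j\ge1/u_{j+1}$, and the claim for $j+1$ is again Lemma \ref{lem:curve} (1).

If $\lambda_j<1$, then $e_j=\lambda_j/u_{j+1}$, and \eqref{eq:induction} says that
$$\chi:=\frac{1+s_j}{1+1/u_j}=\frac{(1+s_j)u_j^2}{u_{j+1}}\ge\frac1{\lambda_{j-1}^2\lambda_j}>1.$$
Put $\eta=\lambda_{j-1}/u_j$. Then $e_{j-1}\ge\eta$ and $\eta\le1/u_j<s_j\le10^{-3}$. Apply Lemma \ref{lem:key} to the ruled model given by (b), with the section determined by $P_j$, with $s'=s_{j+1}$, and with $\eta$ in place of $\epsilon$. We obtain
$$(1+s_{j+1})e_{j+1}\ge\frac{\eta^4(1+s_j)^2}{(1+1/u_j)^4}=\frac{\lambda_{j-1}^4\chi^2}{u_{j+1}^2}\ge\frac1{\lambda_j^2u_{j+1}^2}.$$
This proves the claim. For $j=d$ it gives $2e_du_d^2\ge1$, as required.
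\end{proof}

We now show that the bound is attained. The construction is a variant of the toric examples built from Sylvester-type sequences in \cite[Example 6.3]{Am16}, \cite{Zo24} and \cite[Example 1.4]{Ch23}. The last of these has a fibre of multiplicity $u_{d+1}-1$, which is about half of the multiplicity below.

\begin{exa}\label{exa:sharp}
Let $\epsilon=1/q$ with $q\in\N$, so that the $u_i$ are integers. Put $m=2u_d^2$. On the half-space $h\ge0$, define functions $\psi_i(x_i,\dots,x_d,h)$ by
$$\psi_d=\max\Big\{\frac h{u_d}-x_d,\ x_d-\frac{(u_d-1)h}{u_d^2}\Big\},\qquad
\psi_i=\max\Big\{\frac{x_i}{u_i},\ (u_i+1)\psi_{i+1}-x_i\Big\}.$$

We check that $\psi_i\ge1/u_i$ at nonzero lattice points. For $i=d$ this is clear if $h>u_dx_d$. Otherwise $x_d\ge1$, and the second term is at least $x_d/u_d$. For $i<d$ it is clear if $x_i\ne0$. If $x_i=0$, then $\psi_i\ge(u_i+1)/u_{i+1}=1/u_i$.

Let $\Delta_i=\{\psi_i\le1\}$. Then $\Delta_d$ is the triangle with vertices $(\pm1,0)$ and $(2u_d-1,m)$. For $i<d$, $\Delta_i$ is the pyramid with apex $(-1,0,\dots,0)$ and base $\{u_i\}\times\Delta_{i+1}$. So $\Delta_1$ is a simplex with primitive integral vertices. One facet lies in $h=0$ and contains the origin in its relative interior. The opposite vertex $v$ has $h=m$. The cones over the other facets define a toric contraction $f:X\to\mathbb A^1$ of relative dimension $d$, with $-K_X$ relatively ample. The log discrepancies of toric divisors over $X$ are given by $\psi_1$. Hence $X$ is $\epsilon$-lc, and $f^*0$ is $m$ times a prime divisor.

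Next add a coordinate $g$, and take the inverse images of these cones in the region $|g|\le h/m$. This replaces the ray through $v$ by the rays through $(v,\pm1)$, and log discrepancies are still given by $\psi_1$. Projection to $(h,g)$ defines a toric contraction $X'\to Z'$ of relative dimension $d$, with $X'$ $\epsilon$-lc and $-K_{X'}$ relatively ample. The surface $Z'$ corresponds to the cone spanned by $(m,\pm1)$. The divisor $(1,0)$ over $Z'$ has log discrepancy $1/m$.
\end{exa}

\begin{exa}\label{exa:nine}
Consider the lattice in $\R^3$ generated by $(1,1,-2)$, $(1,-2,1)$ and $(0,1,-2/3)$. The form $h=3(x_1+x_2+x_3)$ maps it onto $\Z$. The coordinates $x_1,x_2$ are integral on it, and it meets the $x_3$-axis in $\Z(0,0,1)$. It follows that $\max_ix_i\ge1$ at all nonzero lattice points with $h\ge0$. The simplex $\{\max_ix_i\le1,\ h\ge0\}$ has primitive vertices, and its vertex $(1,1,1)$ has $h=9$. As above, we get a $1$-lc Fano fibration $X\to\mathbb A^1$ of relative dimension two with a fibre of multiplicity $9$. For general $0\le B\sim_\Q-K_X$, the pair $(X,B)$ is $1$-lc along this fibre by \eqref{eq:snc}. The lc threshold of the fibre is at most $1/9$, whereas $\delta_2(1)=1/8$.
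\end{exa}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A pair which is lc along a closed subset is lc near it \cite[Lemma 2.3]{BC24}. So after shrinking $Z$ around $V$, the pair $(X,B)$ is lc. Let $A$ be its Calabi-Yau function. If $D$ is a prime divisor over $Z$ with centre in $V$, then $\mld_D(A)\ge\epsilon$. Theorem \ref{thm:generalised} gives
$$a(D,Z,B_Z+M_Z)=\lct_D(A)\ge\delta_d(\epsilon).$$

For the last assertion, take $f:X\to\mathbb A^1$ from Example \ref{exa:sharp}. Put $B=H/N$, where $H\in|-NK_X|$ is general and $N$ is large and divisible. Then $(X,B)$ is $\epsilon$-lc, and the lc threshold of $f^*0$ is at most $1/m=\delta_d(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vertical}]
Let $\epsilon\le\epsilon_0(d)$ and $q=\lfloor1/\epsilon\rfloor$. Apply Theorem \ref{thm:main} with $V$ the centre of an arbitrary prime divisor over $Z$, and use Example \ref{exa:sharp} for $1/q\ge\epsilon$. We get
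$$\delta_d(\epsilon)\le\delta_d^{\rm opt}(\epsilon)\le\delta_d(1/q).$$
Both assertions follow, because $u_d$ is a monic polynomial of degree $2^{d-1}$ in $u_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
We may assume that $Z$ is affine. Put $B=H/N$, where $H\in|-NK_X|$ is general and $N$ is large and divisible. As $(X,H)$ is lc, divisors with centre in $H$ have log discrepancy at least $1-1/N\ge\epsilon$ with respect to $(X,B)$. So $(X,B)$ is $\epsilon$-lc vertically over $Z$. The general fibres are rationally connected by \cite{Zh06}. By Theorem \ref{thm:main}, $(Z,B_Z+M_Z)$ is generalised $\delta_d(\epsilon)$-lc.

If $K_Z$ is $\Q$-Cartier, the negativity lemma gives $a(D,Z,0)\ge a(D,Z,B_Z+M_Z)$ for all $D$. This proves (1). If $D$ is a prime divisor on $Z$, and a component of the fibre over its generic point has multiplicity $m'$, then $a(D,Z,B_Z+M_Z)\le1/m'$. This proves (2). The contractions $X'\to Z'$ and $X\to\mathbb A^1$ of Example \ref{exa:sharp} attain the bounds in (1) and (2) respectively.
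\end{proof}

\end{document}
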